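# Hard balls collide at most (log n)^{O(n)} times

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $n$ hard balls moving freely in $\mathbb R^d$, with bounded ratios of masses and radii, undergo at most $\exp(Cn\log\log n)$ elastic collisions. The best previous bounds were $\exp(Cn\log n)$ for identical balls and $\exp(Cn^2\log n)$ in general. Examples with $2^{\lfloor n/2\rfloor}$ collisions are known for every $d\ge2$, so the exponent is now determined up to a factor $\log\log n$.

## 1. Introduction

Let $\operatorname{MaxCol}(n,d)$ be the largest number of elastic collisions of $n$ identical balls in $\mathbb R^d$, simultaneous collisions being excluded. The problem of bounding it goes back to Sinai.

**Previous results.** Vaserstein [11] and Galperin proved that each trajectory has finitely many collisions. Burago, Ferleger and Kononenko [3] proved the uniform bound
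$$\Big(32\sqrt{m_{\max}/m_{\min}}\;(r_{\max}/r_{\min})\,n^{3/2}\Big)^{n^2},$$
and in [4] a bound with exponent $2n^4$ that does not involve the radii. For identical balls, the best upper bound is due to Burdzy [7]:
$$\operatorname{MaxCol}(n,d)\le1600\,\big(1000\cdot32^{5^d}\big)^n\,n^{((3/2)5^d+9/2)n+3/2}.$$
The lower bound $2^{\lfloor n/2\rfloor}$ was proved by Burago and Ivanov [5] for $d\ge3$ and by Qiu [10] for $d=2$.

These results leave open whether there can be $n^{cn}$ collisions for some $c>0$. Burdzy and Duarte [8] studied trajectories with $n^{cn}$ collisions, for a suitable $c$, and thought it likely that none exist. Burdzy [7] identified two separate sources of a factor $n^{cn}$ in his proof, and remarked that he saw no way to reach an exponent $o(n\log n)$. We answer the question in every fixed dimension.

**Theorem 1.** *For all $d\ge1$ and $\mu\ge1$ there is $C=C(d,\mu)$ with the following property. Any $n\ge3$ balls in $\mathbb R^d$ with $m_{\max}/m_{\min}\le\mu$ and $r_{\max}/r_{\min}\le\mu$ undergo at most $(\log n)^{Cn}$ collisions.*

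In particular $\operatorname{MaxCol}(n,d)=n^{o(n)}$. Together with [5, 10], for $d\ge2$,
$$\lfloor n/2\rfloor\log2\ \le\ \log\operatorname{MaxCol}(n,d)\ \le\ C_d\,n\log\log n .$$
We do not determine whether the factor $\log\log n$ can be removed.

One ingredient is a purely exponential bound that holds uniformly in the dimension. Normalize the masses to lie in $[1,\mu]$ and the diameters to lie in $[1/\mu,1]$. Call two balls *near* if their centres are at distance at most $2$. For a time interval $I$, define the *sliding length*
$$\mathcal L(I)=\sum_{i<j}\int_I\mathbf 1_{\{|x_i-x_j|\le2\}}\,|v_i-v_j|\,dt .$$

**Theorem 2.** *For every trajectory and every $I$, $\ \mathcal L(I)\le160\,\mu n^5(20\sqrt\mu)^n$.*

**Method.** Hard balls form a hybrid system with overlapping guards. Burden, Gonzalez, Vasudevan, Bajcsy and Sastry [6] study such systems using two devices. They glue the state space along the resets and use the resulting length metric, so that the order of nearly simultaneous transitions no longer matters. They also relax each guard by giving it its own thin transverse coordinate.

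Both devices have analogues here. In Section 3 we use comparison triangles whose third side is the length of the trajectory, that is, the distance between its endpoints after gluing. For billiards, gluing goes back to [3]. In Section 5 we give each contact normal a small extra coordinate, which makes all the normals independent. This yields a potential of total size $O(n)$ on sets of contacts. Sections 6 and 7 show that each unit of potential can multiply the number of collisions by at most a power of $\log n$.

We borrow virial identities from [9, 11], the monotonicity of momentum in a half-space from [8], the dyadic decomposition of the Rademacher–Menshov theorem, and the passage to a spread subfamily from proofs of sunflower lemmas [1]. The proof uses no earlier collision bound.

## 2. Notation

Give $\mathbb R^{dn}$ the kinetic inner product $\langle u,w\rangle=\sum m_i\,u_i\cdot w_i$. For a pair $e=\{i,j\}$ with $i<j$, put $u_e=u_i-u_j\in\mathbb R^d$, so that $|u_e|\le\sqrt2|u|$. Let $r_e\in[1/\mu,1]$ be the sum of the two radii. The *gap*
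$$g_e(x)=\tfrac12(|x_e|^2-r_e^2)$$
is convex, and $\langle\nabla g_e(x),u\rangle=x_e\cdot u_e$.

It suffices to consider a piecewise linear trajectory $x(t)$ on a compact interval, with finitely many collisions at distinct interior times. Write $v=\dot x$ and $g_e(t)=g_e(x(t))\ge0$. At a collision time $t$, let $e(t)$ be the colliding pair and let $\nu_t=\nabla g_{e(t)}(x(t))$. The elastic law is
$$g_{e(t)}(t)=0,\qquad v(t+)-v(t-)=\lambda_t\nu_t,\quad\lambda_t>0,\qquad\langle\nu_t,v(t+)+v(t-)\rangle=0. \tag{1}$$
After this collision $g_{e(t)}$ increases until the next collision. Hence consecutive collisions involve different pairs.

Constants in $\lesssim$ and $O(\cdot)$ depend only on $d$ and $\mu$.

## 3. Proof of Theorem 2

### Comparison angles

Let $\mathcal P$ be a partition of the balls. Let $I=[a,b]$ be an interval in whose interior no balls from different parts collide. Let $X(t)\in\mathbb R^{dn}\oplus\mathbb R$ list the position of each ball relative to the centre of mass of its part, followed by a last coordinate equal to $1$. Put $\rho=\rho_{\mathcal P}=|X|\ge1$.

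By (1), the speed $V=|\dot X|$ is constant. Between collisions $(\rho^2)''=2V^2$, and at a collision $(\rho^2)'$ jumps by $2\lambda_tr_{e(t)}^2>0$. Therefore
$$\rho(t)^2-V^2t^2\ \text{ is convex on } I. \tag{2}$$
Apply (2) at the point dividing $I$ in the ratio $\rho(a):\rho(b)$. This gives
$$1\le\rho(a)\rho(b)\Big(1-\frac{V^2|I|^2}{(\rho(a)+\rho(b))^2}\Big).$$
Also $|\dot\rho|<V$ if $V>0$. So there is a Euclidean triangle with sides $\rho(a),\rho(b),V|I|$, and it is nondegenerate if $V|I|>0$. Let $\theta_{\mathcal P}(I)\in[0,\pi]$ be its angle opposite the third side.

These angles are superadditive:
$$\theta_{\mathcal P}([a,c])+\theta_{\mathcal P}([c,b])\le\theta_{\mathcal P}([a,b]). \tag{3}$$
To see this when $V>0$, place the triangles for $[a,c]$ and $[c,b]$ on opposite sides of a common side $OC$ of length $\rho(c)$, and call them $OAC$ and $OCB$. Put $h(t)=\rho(t)^2-V^2(t-c)^2$. The cosines of the two angles at $C$ sum to
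$$\frac1{2V\rho(c)}\Big(\frac{h(c)-h(a)}{c-a}-\frac{h(b)-h(c)}{b-c}\Big)\le0,$$
so these angles sum to at least $\pi$. In this situation Alexandrov's lemma [2, Lemma I.2.16] states that, in the triangle with sides $|OA|,|OB|,|AC|+|CB|$, the angle opposite the third side is at least $\angle AOC+\angle COB$. This is (3).

On an interval without collisions, $\theta_{\mathcal P}$ is the angle swept by $X$. The last coordinate of $X$ forces the angular speed to be at least $V/\rho^2$. Thus (3) gives
$$\theta_{\mathcal P}(I)\ge\int_IV\rho^{-2}\,dt. \tag{4}$$

**Lemma 3.** *Let $\mathcal P'$ be obtained from $\mathcal P$ by splitting one part into two parts of masses $m'$ and $m''$. Put $m_*=m'm''/(m'+m'')\ge\frac12$. Suppose that no balls from different parts of $\mathcal P'$ collide in the interior of $I$. Suppose also that, at one endpoint of $I$, a near pair joins the two new parts. Then*
$$\theta_{\mathcal P'}(I)\le\pi\sqrt{8m_*}\;\theta_{\mathcal P}(I).$$

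*Proof.* Let $c',c''$ be the two centres of mass and put $z=\sqrt{m_*}(c'-c'')$. Then $z$ is affine in $t$, and $\rho_{\mathcal P}^2=\rho_{\mathcal P'}^2+|z|^2$. The squared speeds satisfy the analogous identity. Let $0,P_a,P_b$ be a comparison triangle for $\mathcal P'$. Then $0$, $\tilde P_a=(P_a,z(a))$, $\tilde P_b=(P_b,z(b))$ is one for $\mathcal P$.

Say the near pair $\{i,j\}$ occurs at time $a$. At that time
$$|c'-c''|\le|x_i-c'|+|x_j-c''|+2\le\sqrt6\,\rho_{\mathcal P'}.$$
Hence $|\tilde P_a|^2\le(1+6m_*)|P_a|^2\le8m_*|P_a|^2$.

The distance from $\tilde P_a$ to the ray through $\tilde P_b$ is at most $|\tilde P_a|\,\theta_{\mathcal P}(I)$. By projection, it is at least the distance from $P_a$ to the ray through $P_b$. The latter equals $|P_a|\sin\min(\theta_{\mathcal P'}(I),\pi/2)$, which is at least $|P_a|\,\theta_{\mathcal P'}(I)/\pi$. ∎

### The induction

For a set $T$ of times, let $\Gamma(T)$ be the graph of pairs that are near at some time in $T$. Given $\mathcal P$, say that $T$ *connects* if each part of $\mathcal P$ induces a connected subgraph of $\Gamma(T)$. Call $(I,\mathcal P)$ *admissible* if the closed interval $I$ connects and no edge of $\Gamma(\operatorname{int}I)$ joins different parts. Put
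$$H(\mathcal P)=50\mu n^5\,20^{\,n-|\mathcal P|}\Big(\prod_im_i\Big/\prod_{D\in\mathcal P}\operatorname{mass}(D)\Big)^{1/2}.$$
For a split as in Lemma 3, $H(\mathcal P)=20\sqrt{m_*}\,H(\mathcal P')$. In particular $H\ge50\mu n^5$ always.

We prove by downward induction on $|\mathcal P|$ that every admissible pair satisfies
$$\mathcal L(I)\le H(\mathcal P)\,\theta_{\mathcal P}(I). \tag{5}$$
For the partition into singletons, $\mathcal L(I)=0$.

Each pair is near on a finite union of closed intervals. So the times $t$ for which $\{t\}$ connects also form a finite union of closed intervals. At these times $\rho^2\le5\mu n^3$. The integrand of $\mathcal L$, summed over pairs, is at most $n^2V$. By (3) and (4), these times contribute at most
$$5\mu n^5\theta_{\mathcal P}(I)\le0.1\,H(\mathcal P)\,\theta_{\mathcal P}(I).$$

Every other interior time lies in a maximal open interval $J\subset I$ that does not connect. There are finitely many such $J$. The closure $\bar J$ connects: this follows from maximality if an endpoint of $J$ is interior to $I$, and from admissibility otherwise.

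Add to $\Gamma(J)$, one at a time, the edges of $\Gamma(\bar J)$ that lie within parts of $\mathcal P$. Stop just before the number of components drops to $|\mathcal P|$. The components form a partition $\mathcal P'$ such that $(\bar J,\mathcal P')$ is admissible and Lemma 3 applies. By induction,
$$\mathcal L(J)\le H(\mathcal P')\,\theta_{\mathcal P'}(\bar J)\le\frac{\pi\sqrt8}{20}H(\mathcal P)\,\theta_{\mathcal P}(\bar J)\le0.45\,H(\mathcal P)\,\theta_{\mathcal P}(\bar J).$$
A minimal subfamily of the intervals $J$ with the same union splits into two families of disjoint intervals. By (3), their total contribution is at most $0.9\,H(\mathcal P)\theta_{\mathcal P}(I)$. This proves (5).

For an arbitrary compact $I$, take the components of $\Gamma(I)$ as $\mathcal P$ and use $\theta_{\mathcal P}\le\pi$. Theorem 2 follows. ∎

## 4. Estimates in a window

In proving Theorem 1 we may assume that $n$ is large in terms of $d$ and $\mu$, since we can add distant balls at rest. Set
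$$\varepsilon=n^{-10},\qquad\delta=n^{-4},\qquad L=\lfloor\log_2n\rfloor+1 .$$
By Theorem 2 we can cut the trajectory, at non-collision times, into $e^{O(n)}$ *windows* of sliding length at most $\varepsilon$. It remains to show that one window contains $L^{O(n)}$ collisions. From now on all times lie in a fixed window.

Let $E$ be the set of pairs that collide in the window, and let $p$ be the configuration at its start. A colliding pair needs sliding length at least $1$ to stop being near. Hence
$$|x_e(t)-x_e(t')|\le\varepsilon\qquad\text{for all }e\in E\text{ and all }t,t'. \tag{6}$$
Thus $1\lesssim|p_e|\le2$ for $e\in E$. The centres are $1/\mu$-separated, so the graph $E$ has bounded degree and $|E|\lesssim n$. Define the frozen normals $\nu_e=\nabla g_e(p)$. Then $|\nu_t-\nu_{e(t)}|\lesssim\varepsilon$.

Sums over $t$ always run over collision times. For a set of times $J$, put
$$\Lambda(J)=\sum_{t\in J}\lambda_t,\qquad M(J)=\max_{e\in E}\sum_{t\in J,\ e(t)=e}\lambda_t .$$
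For an interval $J$ with non-collision endpoints, let $V(J)$ be the diameter of the set of velocities $v(t)\in\mathbb R^{dn}$ attained in $J$.

Translate each component of $E$ in the configuration $p$ so that one of its balls is at the origin. The resulting vector $q$ satisfies $|q|\lesssim n^{3/2}$ and $\langle\nu_t,q\rangle=x_{e(t)}(t)\cdot p_{e(t)}\gtrsim1$. Therefore
$$\sum c_t\le n^2\Big|\sum c_t\nu_t\Big|\qquad\text{whenever all }c_t\ge0. \tag{7}$$
In particular,
$$V(J)\lesssim\Lambda(J)\le n^2V(J),\qquad M(J)\le\Lambda(J)\lesssim nM(J). \tag{8}$$

**Lemma 4 (gaps).** *Let $e\in E$ and $t_1<s<t_2$. Then*
$$g_e(s)\le\max\big(g_e(t_1),g_e(t_2)\big)+O\Big(\sum_{t_1<t<t_2}\min(t-t_1,t_2-t)\,\lambda_t\Big). \tag{9}$$
*If $e$ collides in both $[t_1,s)$ and $(s,t_2]$, then*
$$g_e(s)\lesssim\min(s-t_1,t_2-s)\,M([t_1,t_2]). \tag{10}$$

*Proof.* Between collisions $g_e''=|v_e|^2\ge0$. At a collision time $t$, the derivative $g_e'$ jumps by $O(\lambda_t)$, and it does not jump unless $e(t)$ meets $e$. Only $O(1)$ pairs in $E$ meet $e$.

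Now $g_e(s)$ equals its linear interpolant minus $\int\mathcal G(s,t)\,g_e''(dt)$, where $\mathcal G$ is the Green function of $[t_1,t_2]$. It satisfies
$$0\le\mathcal G(s,t)\le\min(s-t_1,\ t_2-s,\ t-t_1,\ t_2-t).$$
This gives (9). The same formula between two collisions of $e$ gives (10). ∎

**Lemma 5 (energy).** *Let $s,b$ be non-collision times. With both sums over the collisions between $s$ and $b$,*
$$\Big|\sum|t-s|\,\lambda_t\nu_t\Big|^2\le2\sum|t-s|\,\lambda_t\,g_{e(t)}(s). \tag{11}$$
*If $J=[s,s']$ has non-collision endpoints and $S$ contains every pair colliding in $J$, then*
$$V(J)^2\,|J|\lesssim M(J)\sum_{e\in S}\big(g_e(s)+g_e(s')\big). \tag{12}$$

*Proof.* The vector $Z_s(t)=(t-s)v(t)-x(t)+x(s)$ vanishes at $s$ and is constant between collisions. As $t$ moves away from $s$ through a collision, $Z_s$ changes by $|t-s|\lambda_t\nu_t$. By (1) and the convexity of $g_{e(t)}$, the quantity $|Z_s|^2$ changes by
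$$2|t-s|\,\lambda_t\,\langle\nu_t,x(s)-x(t)\rangle\le2|t-s|\,\lambda_t\,g_{e(t)}(s).$$
Summing proves (11).

For a non-collision time $b\in J$, it follows that $|Z_s(b)|^2\le2|J|M(J)\sum_{e\in S}g_e(s)$, and likewise for $s'$. Moreover $Z_s(b)-Z_{s'}(b)=|J|(v(b)-\bar v)$, where $\bar v$ is the mean velocity on $J$. This gives (12). ∎

A *block* is a nonempty set $B$ of consecutive collision times, and $S(B)=\{e(t):t\in B\}$ is its set of pairs. A subset of $B$ is *full* if it has the same set of pairs. A non-collision time $s$ is *central* for $B$ if the parts of $B$ before and after $s$ are both full.

Suppose that $B$ has a central time. Let $\alpha$ be the first time for which $B\cap(-\infty,\alpha]$ is full, and $\beta$ the last time for which $B\cap[\beta,\infty)$ is full. The central times are exactly the non-collision times in $\operatorname{core}B=[\alpha,\beta]$.

**Lemma 6 (cores).** *If a full block $B'\subset B$ has a central time, then*
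$$|\operatorname{core}B|\;\Lambda(B)\le n^9\operatorname{diam}(B')\,\Lambda(B').$$

*Proof.* Put $D(s)=\max_{e\in S(B)}g_e(s)$. For a central time $s$ of $B$, apply (7) and (11) on each side of $s$ to get
$$\sum_{t\in B}|t-s|\,\lambda_t\le4n^4D(s). \tag{13}$$
Let $s_0$ be central for $B'$, and hence for $B$. By (10), $D(s_0)\lesssim\operatorname{diam}(B')\Lambda(B')$.

Let $s$ be another central time of $B$. Each $e\in S(B)$ has a collision in $B$ on the side of $s$ opposite to $s_0$. Apply (9) between $s_0$ and that collision, and then (13) at $s_0$. This gives $D(s)\lesssim n^4D(s_0)$.

So for any central times $s,s'$ of $B$,
$$|s-s'|\,\Lambda(B)\le\sum_{t\in B}(|t-s|+|t-s'|)\lambda_t\lesssim n^8D(s_0).$$
The lemma follows since $n$ is large. ∎

## 5. A potential on sets of pairs

For $\sigma\in\mathbb R^E$, put
$$A\sigma=\sum_e\sigma_e\nu_e,\qquad\|\sigma\|^2=|A\sigma|^2+\delta^2\sum_e\sigma_e^2=\sigma\cdot G\sigma .$$
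Thus $G$ is the Gram matrix of the frozen normals after each receives its own extra coordinate of size $\delta$. Its entries are $O(1)$, and $G_{ef}=0$ when $e\cap f=\emptyset$. By Cauchy–Schwarz,
$$|\sigma|_1\lesssim n^{9/2}\|\sigma\|. \tag{14}$$

### The momentum term

For each coordinate axis, number the balls in decreasing order of that coordinate in $p$. For each dyadic segment $\{j2^k+1,\dots,(j+1)2^k\}\subset\{1,\dots,n\}$, form the vector $w\in\mathbb R^{dn}$ that equals the unit vector of the axis on these balls and is zero on the others. Let $\mathcal W$ be the family of all these vectors. Then $|w|\lesssim\sqrt n$ and $\sum_{w\in\mathcal W}|w|^2\lesssim nL$.

**Lemma 7.** *For each $\xi\in\mathbb R^E$ with $\xi\ge0$, there are at most $L$ distinct vectors $w\in\mathcal W$ such that $\max_e\xi_e\lesssim\sum_w\langle w,A\xi\rangle$.*

*Proof.* Let $e$ attain the maximum. Choose an axis along which $p_e$ has a component of size $\gtrsim1$. Take an initial segment of the corresponding order that contains exactly one ball of $e$. It is a disjoint union of at most $L$ dyadic segments. Let $h$ be the sum of their vectors.

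If a pair $f$ has exactly one ball in the initial segment, then $\langle h,\nu_f\rangle$ is the absolute value of the chosen component of $p_f$. Otherwise it is zero. Hence $\langle h,A\xi\rangle\gtrsim\xi_e$. ∎

For $S\subset E$ and $w\in\mathcal W$, define
$$\Phi_w(S)=\max\big\{2\langle w,A\omega\rangle-\|\omega\|^2:\ \omega\ge0,\ \operatorname{supp}\omega\subset S\big\},$$
and let $\omega_w(S)$ be the unique maximizer. Optimality under scaling gives $\Phi_w(S)=\|\omega_w(S)\|^2\le|w|^2$.

At the maximizer, the derivative in every feasible direction is nonpositive. Expanding the quadratic objective there gives
$$\langle w,A\xi\rangle\le\omega_w(S)\cdot G\xi\qquad(\xi\ge0,\ \operatorname{supp}\xi\subset S), \tag{15}$$
$$\|\omega_w(S)-\omega_w(T)\|^2\le\Phi_w(S)-\Phi_w(T)\qquad(T\subset S). \tag{16}$$
The function $\Phi=\sum_w\Phi_w$ is nondecreasing, and $0\le\Phi\lesssim nL$.

### The locality term

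Tile $\mathbb R^d$ by a grid of cubes of side $L^2$. Partition $E$ into *classes* according to the cube containing the midpoint of the pair in $p$. Each class has $O(L^{2d})$ pairs, hence at most $L^{2d+1}$.

Call a pair *exceptional* if its midpoint is within distance $2$ of the boundary of its cube. Averaging over translates, we choose the grid so that $O(n/L^2)$ pairs are exceptional. Non-exceptional pairs in different classes share no ball.

Write $G_S$ for a principal submatrix, with empty determinants equal to $1$. Define
$$\Psi(S)=\sum_{\text{classes }\mathcal C}\log\det G_{S\cap\mathcal C}-\log\det G_S .$$

**Lemma 8.** *The function $\Psi$ is nondecreasing, and $0\le\Psi\lesssim n/L$.*

*Suppose that $T\subset S$ and $\Psi(S)-\Psi(T)\le1$. Let $F=S\setminus T$, and let $U$ be the union of the classes meeting $F$. Then for each $\sigma$ supported on $S$ there is $\sigma'$ supported on $S\cap U$ with*
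$$\sigma'|_F=\sigma|_F,\qquad\|\sigma'\|\le2\|\sigma\|.$$

*Proof.* For disjoint sets $F,T$, let
$$G[F|T]=G_F-G_{FT}G_T^{-1}G_{TF}$$
be the Schur complement. Its quadratic form assigns to a vector on $F$ the least value of $\|\sigma\|^2$ among its extensions $\sigma$ supported on $F\cup T$. Hence $G[F|T]$ decreases as $T$ grows, and $\delta^2\mathrm{Id}\le G[F|T]\le G_F$. Its principal submatrix on $F'\subset F$ is $G[F'|T]$. Also $\det G_{F\cup T}=\det G_T\,\det G[F|T]$.

For any $T\subset S$, with $F$ and $U$ defined as in the statement, we obtain
$$\begin{aligned}\Psi(S)-\Psi(T)&=\sum_{\mathcal C\subset U}\log\det G[F\cap\mathcal C\,|\,T\cap\mathcal C]-\log\det G[F|T]\\&\ge\sum_{\mathcal C\subset U}\log\det G[F\cap\mathcal C\,|\,T\cap U]-\log\det G[F|T]\\&\ge\log\det G[F\,|\,T\cap U]-\log\det G[F|T]\ \ge\ 0.\end{aligned}$$
The third line uses Fischer's inequality: the determinant of a positive definite matrix is at most the product of the determinants of its diagonal blocks. So $\Psi$ is nondecreasing, and $\Psi(\emptyset)=0$.

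Now let $S=E$ and let $T$ be the set of non-exceptional pairs. Then $G_T$ is block diagonal with respect to the classes, so $\Psi(T)=0$. The first line above and Hadamard's inequality give $\Psi(E)\lesssim|F|\log(1/\delta)\lesssim n/L$.

Finally, suppose $\Psi(S)-\Psi(T)\le1$. The eigenvalues of $G[F\,|\,T\cap U]$ relative to $G[F|T]$ are all at least $1$, and their product is at most $\exp(1)<4$. Hence $G[F\,|\,T\cap U]\le4\,G[F|T]$, which is the last assertion. ∎

Our potential is
$$\Theta(S)=|S|+\Phi(S)/L+L\,\Psi(S).$$
Each of its three terms is nonnegative and nondecreasing, and
$$\Theta(E)\lesssim n. \tag{17}$$

## 6. Few short blocks retain most of the potential

Put $K=L^6$ and $Q=L^{2d+15}$.

**Proposition 9.** *Let $B$ be a block, $S=S(B)$, $\tau>0$ and $\ell\in\{1,\dots,L\}$. Consider a family of blocks $B'\subset B$ at mutual distances at least $\tau$. Suppose that each has a central time and satisfies*
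$$\operatorname{diam}B'\le\varepsilon\tau,\qquad\Theta(S)-\Theta(S(B'))\le\ell .$$
*Then the family has fewer than $Q^{3\ell}$ members.*

*Proof.* Suppose that it has at least $Q^{3\ell}$ members. We will find an interval on which $V\lesssim L^{-2}M$ and $M\lesssim L^{3/2}V$. This is impossible for large $n$.

**Step 1: choosing members.** For a nonempty subfamily $\mathcal F$, let $S^\circ(\mathcal F)$ be the union of the sets $S(B')$ over $B'\in\mathcal F$. Let $S^*(\mathcal F)$ be the set of pairs of the smallest block containing all its members. Then $S^\circ\subset S^*\subset S$ and $|S^\circ|\ge|S|-\ell$.

Fix $\mathcal F$ maximizing
$$|\mathcal F|\;Q^{-|S^\circ(\mathcal F)|-|S^*(\mathcal F)|}.$$
Comparison with the whole family gives $|\mathcal F|\ge Q^{3\ell-2\ell}\ge Q$. By maximality, every subfamily of $\mathcal F$ with more than $|\mathcal F|/Q$ members has the same $S^\circ$ and $S^*$ as $\mathcal F$.

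Call $S^\circ\setminus S(B')$ the *petal* of the member $B'$. A petal has at most $L$ pairs. Each pair lies in the petals of at most $|\mathcal F|/Q$ members, since those members form a subfamily with smaller $S^\circ$.

Split $\mathcal F$, in time order, into $4K+1$ consecutive groups, each of size at least $|\mathcal F|/(10K)$. Choose one member from each even-numbered group so that no class meets two of the chosen petals. This can be done greedily. The petals already chosen meet at most $2KL$ classes, so they exclude at most
$$2KL\cdot L^{2d+1}\cdot|\mathcal F|/Q<|\mathcal F|/(10K)$$
members.

Label the chosen members $B_a$, for $a=\pm1,\dots,\pm K$, in time order. Choose a central time $s_a$ of $B_a$. Write $S_a=S(B_a)$ and $F_a=S^\circ\setminus S_a$. Every odd-numbered group spans a block whose set of pairs is $S^*$. Thus every pair in $S^*$ collides between any two successive times $s_a$, and no other pair does.

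**Step 2: choosing an interval.** Put $J_k=[s_{-k},s_k]$. The block spanned by $\mathcal F$ contains $J_K$ in its core. The collisions in $J_2$ form a full sub-block with central time $s_1$. By Lemma 6,
$$|J_K|\,\Lambda(J_K)\le n^9|J_2|\,\Lambda(J_2).$$
By (8), the function $f(k)=|J_k|\,V(J_k)\,M(J_k)$ therefore satisfies $f(K)\lesssim n^{21}f(2)$. Hence some $k\in[2,K-4]$ has $f(k+4)\le(1+O(L/K))f(k)$.

Fix this $k$, and write $J=J_{k+4}$, $V=V(J_k)$ and $M=M(J_k)>0$. All three factors of $f$ are nondecreasing, so
$$|J|-|J_k|\lesssim L^{-5}|J_k|,\qquad V(J)\le2V,\qquad M(J)\le2M. \tag{18}$$
Since $s_a$ is central for $B_a$, (10) gives
$$g_e(s_a)\lesssim\varepsilon\tau M\qquad(e\in S_a,\ |a|\le k+3). \tag{19}$$

**Step 3: $V$ is small compared with $M$.** Each of the at most $L$ pairs $e\in S^*\setminus S_k$ collides in both $(s_{k-1},s_k)$ and $(s_k,s_{k+1})$. By (10) and (18), it satisfies $g_e(s_k)\lesssim L^{-5}|J_k|M$.

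For the pairs in $S_k$, use (19) and $\tau\le s_{k+1}-s_k\lesssim L^{-5}|J_k|$. The same estimates hold at $s_{-k}$. Therefore
$$\sum_{e\in S^*}\big(g_e(s_{-k})+g_e(s_k)\big)\lesssim L^{-4}|J_k|\,M,$$
and (12) yields
$$V\lesssim L^{-2}M. \tag{20}$$

**Step 4: slopes of the gaps.** Let $\bar v$ be the mean velocity on $J$, and let $e\in E$. On $J$ we have $x_e(t)=\text{const}+t\bar v_e+O(V|J|)$. By (6), $|\bar v_e|\,|J|\le\varepsilon$ and $|x_e(t)-p_e|\le\varepsilon$. Writing $g_e'=x_e\cdot(v_e-\bar v_e)+x_e\cdot\bar v_e$, we get
$$g_e'(t)=\langle\nu_e,v(t)\rangle+b_e+\gamma_et+O(\varepsilon V),$$
where $b_e$ is a constant and $\gamma_e=|\bar v_e|^2\ge0$.

Consider the four intervals
$$I_0=[s_{-k-3},s_{-k-2}],\quad I_1=[s_{-k-1},s_{-k}],\quad I_2=[s_k,s_{k+1}],\quad I_3=[s_{k+2},s_{k+3}].$$
Let $c_i$ be the midpoint of $I_i$. Let $u^i$ and $y^i_e$ be the means of $v$ and $g_e'$ on $I_i$. Put $\zeta=n^{-8}V$. Then
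$$y_e^i=\langle\nu_e,u^i\rangle+b_e+\gamma_ec_i+O(\zeta). \tag{21}$$
Each $I_i$ has length at least $\tau$, and $M\le n^2V$ by (8). So (19) gives
$$y_e^i=O(\zeta)\quad\text{if }e\in S^\circ\text{ lies in neither petal belonging to an endpoint of }I_i. \tag{22}$$

*Claim.* Let $i\in\{1,2\}$ and let $s_a$ be an endpoint of $I_i$. Then every $\sigma$ supported on $S^\circ$ satisfies
$$\Big|\sum_{e\in F_a}\sigma_ey_e^i\Big|\lesssim\|\sigma\|\,V. \tag{23}$$

To prove this, write $c_i=\kappa c_0+(1-\kappa)c_3$ with $0<\kappa<1$, and put $u=u^i-\kappa u^0-(1-\kappa)u^3$. Then $|u|\le2V$. By (21),
$$y_e^i-\kappa y_e^0-(1-\kappa)y_e^3=\langle\nu_e,u\rangle+O(\zeta).$$
Let $U$ be the union of the classes meeting $F_a$. No other chosen petal meets $U$. So (22) gives
$$\mathbf 1_{F_a}(e)\,y_e^i=\langle\nu_e,u\rangle+O(\zeta)\qquad(e\in S^\circ\cap U).$$
We have $\Psi(S^\circ)-\Psi(S_a)\le\Psi(S)-\Psi(S_a)\le\ell/L\le1$. Let $\sigma'$ be given by Lemma 8 for the sets $S_a\subset S^\circ$. Then
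$$\sum_{e\in F_a}\sigma_ey_e^i=\langle A\sigma',u\rangle+O(\zeta|\sigma'|_1).$$
By (14), both terms are $O(\|\sigma'\|V)$. This proves the claim.

**Step 5: $M$ is not much larger than $V$.** Averaging $v(t_2)-v(t_1)$ over $t_1\in I_1$ and $t_2\in I_2$ gives
$$u^2-u^1=\sum_{t\in J_{k+1}}\varphi_t\lambda_t\nu_t,$$
where $0\le\varphi_t\le1$, and $\varphi_t=1$ on $J_k$. Put $\xi_e=\sum_{e(t)=e}\varphi_t\lambda_t$. Then $\xi\ge0$ is supported on $S^*$, and
$$\max_e\xi_e\ge M,\qquad|\xi|_1\lesssim n^2V,\qquad A\xi=u^2-u^1+O(\zeta).$$
Hence $\|\xi\|\lesssim V$. Since $\gamma_e\ge0$ and $c_2>c_1$, (21) gives
$$(G\xi)_e=\langle\nu_e,A\xi\rangle+\delta^2\xi_e\le y_e^2-y_e^1+O(n^{-6}V). \tag{24}$$

Fix $w\in\mathcal W$, and let $a$ range over the four indices $\pm k,\pm(k+1)$. Write $\omega^*,\omega^\circ,\omega^a$ for $\omega_w(S^*),\omega_w(S^\circ),\omega_w(S_a)$. Put
$$\Delta_w=\sum_a\big(\Phi_w(S)-\Phi_w(S_a)\big).$$
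By (16), both $\|\omega^*-\omega^\circ\|$ and $\|\omega^\circ-\omega^a\|$ are at most $\sqrt{\Delta_w}$. By (14), $|\omega^\circ|_1\lesssim n^5$. Using (15), then (24) and $\omega^\circ\ge0$, we get
$$\begin{aligned}\langle w,A\xi\rangle\le\omega^*\cdot G\xi&\le\omega^\circ\cdot G\xi+O(V\sqrt{\Delta_w})\\&\le\omega^\circ\cdot(y^2-y^1)+O(V\sqrt{\Delta_w}+V/n).\end{aligned}$$

By (22), up to an error $O(V/n)$, the product $\omega^\circ\cdot y^i$ is the sum of $\sum_{e\in F_a}\omega_e^\circ y_e^i$ over the two endpoints $s_a$ of $I_i$. The vector $\omega^a$ vanishes on $F_a$. So (23), with $\sigma=\omega^\circ-\omega^a$, bounds each such term by $O(V\sqrt{\Delta_w})$. Therefore
$$\langle w,A\xi\rangle\le O\big(V\sqrt{\Delta_w}+V/n\big).$$
The hypothesis on $\Theta$ gives $\sum_{w\in\mathcal W}\Delta_w\le4L\ell\le4L^2$. By Lemma 7 and Cauchy–Schwarz,
$$M\lesssim V\big(\sqrt{L\cdot4L^2}+L/n\big)\lesssim L^{3/2}V.$$
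This contradicts (20) for large $n$. ∎

## 7. Proof of Theorem 1

We arrange the collisions of the window in a tree. Its nodes are blocks, its root is the block of all collisions, and its leaves are the single collisions. The children of a block $B$ will partition $B$, and none will be full in $B$. So the tree has depth at most $|E|$.

**The tree.** Let $B$ have at least two elements, so that $|S(B)|\ge2$. We use the following observation.

*A block $B'\subset B$ that is not full, or that has no central time, splits into at most three blocks that are not full in $B$.*

Indeed, suppose that $B'$ is full, and let $t$ be the last element of its shortest full initial segment. The part before $t$ and the set $\{t\}$ are not full. The part after $t$ is not full either, since otherwise a time just after $t$ would be central.

If $B$ has no central time, the observation gives at most three children.

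Otherwise, the parts of $B$ strictly before and strictly after its core are not full. Each is a child if it is nonempty. Partition the core into $n^{10}$ intervals of length $\tau=\varepsilon|\operatorname{core}B|$, called *cells*. By Lemma 6, the collisions in one cell cannot form a full block with a central time. The observation splits them into at most three blocks, which we call the *inner children* belonging to that cell.

**Prices and weights.** Write $\Theta(B)$ for $\Theta(S(B))$. The *price* $\ell(c)$ of a cell $c$ of $B$ is the least $\ell\in\{1,\dots,L\}$ for which $c$ contains a block $B'$ that has a central time and satisfies
$$\operatorname{diam}B'\le\varepsilon\tau,\qquad\Theta(B)-\Theta(B')\le\ell .$$
If there is no such $\ell$, set $\ell(c)=L$.

Apply Proposition 9 separately to the even-numbered and odd-numbered cells. For $\ell<L$, it shows that at most $2Q^{3\ell}$ cells have price $\ell$. The same holds for $\ell=L$, because $n^{10}\le Q^{3L}$. Thus
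$$\sum_cQ^{-4\ell(c)}\le2\sum_{\ell\ge1}Q^{-\ell}\le1.$$
Give each inner child belonging to $c$ the weight $\frac15Q^{-4\ell(c)}$. Give every other child the weight $\frac15$. The weights of the children of any node sum to at most $1$. Consequently the products of the weights along all root-to-leaf paths also sum to at most $1$.

**The weight of a path.** Fix such a path. Let $B_1\supset\dots\supset B_h$ be the nodes at which it passes to an inner child. Let $c_i$ be the cell used at $B_i$, and $\tau_i$ its length.

Since $B_{i+1}\subset c_i$, we have $\tau_{i+1}\le\varepsilon\tau_i$. For $i\le h-2$, the block $B_{i+2}$ has a central time and lies in both $c_i$ and $c_{i+1}$. So its diameter is at most $\varepsilon\tau_i$, and the definition of price gives
$$\ell(c_i)\le1+\Theta(B_i)-\Theta(B_{i+2}).$$
The last two prices are each at most $L$. Summing and using (17),
$$\sum_{i=1}^h\ell(c_i)\le|E|+2\Theta(E)+2L\lesssim n .$$

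Every path therefore has weight at least $5^{-|E|}Q^{-O(n)}=L^{-O(n)}$. So the tree has at most $L^{O(n)}$ leaves, and the window contains at most $L^{O(n)}$ collisions. There are $e^{O(n)}$ windows, and $L\lesssim\log n$. This proves Theorem 1. ∎
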